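# The Escauriaza–Seregin–Šverák theorem for one directional derivative or two components

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a strong solution of the three-dimensional Navier–Stokes equations cannot blow up while one directional derivative of the velocity stays bounded in $L^{3/2}$. The same holds for two vorticity components in $L^{3/2}$, and for two velocity components in $L^3$. No smallness and no hypothesis on the other components is needed. The two velocity components may be chosen anew at each time, with no regularity in time. We also answer a question of Liu and Zhang on time-dependent directions for singularities that are of Type I in two components.

## 1. Introduction

Let $u$ be the maximal strong solution, on $\mathbb R^3\times[0,T)$, of
$$\partial_tu+u\cdot\nabla u-\Delta u+\nabla P=0,\qquad \operatorname{div}u=0,\qquad u(0)=u_0\in H^1 .$$
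Write $\omega=\operatorname{curl}u$ and $a_h=(a_1,a_2)$.

The Ladyzhenskaya–Prodi–Serrin criterion excludes blow-up when $u\in L^q_tL^p_x$ with $2/q+3/p=1$ and $q<\infty$. The endpoint $u\in L^\infty_tL^3_x$ is the theorem of Escauriaza, Seregin and Šverák [ESS], extended to Besov spaces in [GKP]. A central question is how much of the solution such a criterion must control.

### Previous results

The following scale-invariant conditions are known to exclude blow-up. All require a finite time exponent $q$.

* **Two velocity components:** $u_h\in L^q_tL^p_x$ with $2/q+3/p=1$ and $p>3$ (Bae–Choe [BC]).
* **Two vorticity components:** $\omega_h\in L^q_tL^p_x$ with $2/q+3/p=2$ and $3/2<p<\infty$ (Chae–Choe [CC]).
* **One derivative:** $\partial_3u\in L^q_tL^p_x$ with $2/q+3/p=2$. Kukavica and Ziane [KZ] treated $9/4\le p\le3$. Work of Cao, Skalák, Chen–Fang–Zhang and others extended this to $3/2<p\le6$; see [CFZ, M].
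* **One velocity component:** $u_3\in L^q_t\dot H^{1/2+2/q}$ [CZ, CZZ, HLLZ], with recent Besov refinements [LYZ, GXZ]. Another such condition is $u_3\in L^{q,1}_tL^p_x$ with $2/q+3/p=1$ ([WWZ], after [CW]).

Liu and Zhang [LZ] replaced $u_3\in L^2_t\dot H^{3/2}$ by $u\cdot\beta(t)\in L^2_t\dot H^{3/2}$ for a piecewise $H^1$ unit vector $\beta$. They asked whether $\beta$ can be arbitrary.

At $q=\infty$ these methods need smallness; see for instance [CGZ]. Anisotropic versions of [ESS], such as [WZ], assume a critical bound on all three components. Miller's survey [M, §2] poses the endpoint cases for $\omega_h$ and $\partial_3u$ as open problems.

### New results

The first theorem solves both of those problems.

**Theorem 1.** If $T<\infty$, then
$$\limsup_{t\to T}\|\partial_3u(t)\|_{L^{3/2}}=\infty\qquad\text{and}\qquad\limsup_{t\to T}\|\omega_h(t)\|_{L^{3/2}}=\infty .$$

The second removes one component from the whole-space theorems of [ESS] and [GKP]. The direction is minimized separately at each time.

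**Theorem 2.** If $T<\infty$, then
$$\limsup_{t\to T}\ \inf_{\beta\in\mathbb S^2}\|u(t)\times\beta\|_{L^3}=\infty,$$
$$\limsup_{t\to T}\ \inf_{\beta\in\mathbb S^2}\big(\|u(t)\cdot\beta\|_{L^3}+\|\omega(t)\cdot\beta\|_{L^{3/2}}\big)=\infty .$$
Both statements remain true with $L^3$ and $L^{3/2}$ replaced by $\dot B^{-1+3/p}_{p,q}$ and $\dot B^{-2+3/p}_{p,q}$, for any $3<p,q<\infty$.

The third answers the question of Liu and Zhang under a Type I hypothesis on two components.

**Theorem 3.** Suppose that $T<\infty$ and $\sup_{t<T}\inf_{\gamma\in\mathbb S^2}\|u(t)\times\gamma\|_{L^{3,\infty}}<\infty$. Then
$$\int_0^T\min_{\beta\in\mathbb S^2}\|u\cdot\beta\|_{\dot H^{3/2}}^2\,dt=\infty\qquad\text{and}\qquad\int_0^T\min_{\beta\in\mathbb S^2}\|u\cdot\beta\|_{L^p}^q\,dt=\infty$$
whenever $3<p\le\infty$ and $2/q+3/p=1$.

We do not settle their question without this hypothesis, nor the endpoint case for $u_3$ alone.

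### Method

Backward uniqueness can be used only once a scale-invariant bound on the whole solution is available. Our hypotheses give no such bound at a fixed time, since they allow long columnar flows of arbitrary strength. The main work is to derive one from the equation (Propositions 6 and 8).

For Theorem 1 we follow the energy of a horizontal slab backward in time, doubling its thickness whenever the dissipation is moderate. If this energy is very large, a limit produces a planar Euler flow with square-integrable vorticity whose energy concentrates. The DiPerna–Lions theory forbids this. Slab energies were used by Chae and Wolf [CW], and Euler limits of Type II singularities by Seregin [S].

For Theorem 2 we estimate the energy flux through dyadic frequencies, as in [CCFS]. The hypothesis makes this flux subquadratic in a critical norm. The resulting bound is in the spirit of the self-improving estimates of [CP].

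## 2. Conventions and quoted results

After moving the initial time, we assume $u\in C^1([0,T);H^m)$ for all $m$. We write $\|\cdot\|_p$ for the $L^p$ norm, $\langle x\rangle=(1+|x|^2)^{1/2}$, and $Q_r(y,t)=B_r(y)\times(t-r^2,t)$. A point $z$ is *singular* if the solution is unbounded in every $Q_r(z)$.

We use the following known results.

**(A) Compactness and persistence of singularities** ([RS]; [AB, Lemma 2.2, Proposition 2.3]). Let $(v_n,P_n)$ be suitable weak solutions bounded in $L^3(Q_1)\times L^{3/2}(Q_1)$. A subsequence converges on each $Q_\rho$, $\rho<1$, to a suitable weak solution, strongly for $v_n$ and weakly for $P_n$. If $\|v_n\|_{L^\infty(Q_\rho)}\to\infty$ for every $\rho$, the limit is singular at the origin.

**(B) Local regularity** ([CKN], [Se]). A suitable weak solution is locally bounded off a relatively closed set of one-dimensional parabolic measure zero. If $T<\infty$, then $u$ has a singular point $(x_0,T)$. If a suitable solution $v$ is bounded on $Q_1$, all its spatial derivatives are bounded on $Q_{1/2}$ in terms of $\|v\|_{L^\infty(Q_1)}$ and $\|\nabla v\|_{L^2(Q_1)}$.

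**(C) Backward uniqueness and unique continuation** ([ESS, Theorems 5.1 and 4.1]). Let $f,\nabla f,\nabla^2f,\partial_tf$ be bounded on $\Omega\times(t_1,t_2)$, with $|\partial_tf-\Delta f|\le C(|f|+|\nabla f|)$. Then $f\equiv0$ in each of the following cases:

* $\Omega$ is a half-space and $f(t_2)=0$;
* $\Omega=\mathbb R^3$ and $f$ vanishes on a fixed half-space for all $t$.

**(D) A Liouville theorem** ([AB, Theorem 4.1]). Let $v$ be a bounded mild solution on $\mathbb R^3\times(-\infty,0]$ that is bounded in $L^{3,\infty}$. If $\mu v(\mu\,\cdot,0)\to0$ in distributions as $\mu\to\infty$, then $v\equiv0$.

## 3. A scale-invariant bound from one derivative

For $0<\varepsilon\le1/4$ let
$$\phi(x)=\langle x_3\rangle^{-3/2}\langle x_h\rangle^{-\varepsilon}.$$
In this section the constants implicit in $\lesssim$ are absolute. In particular, they do not depend on $\varepsilon$. We have
$$\phi(x)\lesssim\langle x-y\rangle^{7/4}\phi(y),\quad|\nabla\phi|+|\Delta\phi|\lesssim\phi,\quad|\nabla_h\phi|\le\varepsilon\langle x_h\rangle^{-1}\phi,\quad|x_3\phi|^3\le\phi .\tag{1}$$
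Define the scale-invariant quantities
$$F(y,r,t)=\frac1r\int\phi\Big(\frac{x-y}r\Big)|u|^2dx,\qquad D(y,r,t)=r\int\phi\Big(\frac{x-y}r\Big)|\nabla u|^2dx .$$
Let $F^{\rm out}$ be the part of $F$ coming from $|x_h-y_h|\ge r$. Note that
$$F\lesssim\sup_{x_3}\int|u|^2dx_h\lesssim\|u\|_2\|\partial_3u\|_2 .\tag{2}$$
Thus $\sup_{y,r}F^{1/2}$ is a norm dominated by the $H^1$ norm, and it is continuous in $t$.

### 3.1. Estimates at a fixed time

**Lemma 4.** Let $1\le K\le M$. Suppose that at time $t$ we have $\|\partial_3u\|_{3/2}\le K$ and $\sup_{y,r}F\le M^2$. Put $\lambda=1+D(y,r,t)/M^2$. There are absolute constants $C_0\ge1$ and $c_0>0$ such that, at every $(y,r)$,
$$r^2\partial_tF+2D\le C_0M^2\big(\varepsilon M\lambda^{1/2}+K\lambda^{5/6}\big),\tag{3}$$
$$F(y,2r,t)-F(y,r,t)\ge c_0\varepsilon F^{\rm out}(y,r,t)-C_0KM\lambda^{1/4},\tag{4}$$
$$\int_{B_r(y)}\big(|u|^3+|P|^{3/2}\big)dx\le C_0M^3\lambda^{3/4}.\tag{5}$$

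*Proof.* By scaling and translation, take $y=0$ and $r=1$.

**Step 1: estimates on cubes.** Set
$$\bar u(x)=\int_0^1u(x+se_3)\,ds,\qquad w=u-\bar u .$$
For $\nu\in\mathbb Z^3$ let $I_\nu=\nu+[-2,2]^3$ and $I_\nu^*=\nu+[-3,3]^3$, and put
$$a_\nu=\|u\|_{L^2(I_\nu^*)},\qquad b_\nu=\|u\|_{H^1(I_\nu^*)},\qquad k_\nu=\|\partial_3u\|_{L^{3/2}(I_\nu^*)} .$$
The hypotheses give
$$a_\nu\lesssim M,\quad\sum\phi(\nu)a_\nu^2\lesssim M^2,\quad\sum\phi(\nu)b_\nu^2\lesssim\lambda M^2,\quad\sum k_\nu^{3/2}\lesssim K^{3/2}.\tag{6}$$

On every horizontal section $\Sigma$ of $I_\nu$, Minkowski's inequality gives
$$\|\bar u\|_{L^2(\Sigma)}\lesssim a_\nu,\qquad\|\bar u\|_{H^1(\Sigma)}\lesssim b_\nu,\qquad\|w\|_{L^{3/2}(\Sigma)}\lesssim k_\nu .$$
Apply the planar Gagliardo–Nirenberg inequality $\|f\|_{s_2}\lesssim\|f\|_{s_1}^{s_1/s_2}\|f\|_{H^1}^{1-s_1/s_2}$ on each section and integrate in $x_3$. With norms taken on $I_\nu$, this gives
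$$\|\bar u\|_3^3\lesssim a_\nu^2b_\nu,\qquad\|\bar u\|_6\lesssim a_\nu^{1/3}b_\nu^{2/3},\qquad\|w\|_3^3\lesssim k_\nu^{3/2}b_\nu^{3/2}.\tag{7}$$
On the same cube,
$$\|w\|_{3/2}+\|\partial_3\bar u\|_{3/2}\lesssim k_\nu,\qquad\|w\|_6+\|\bar u\|_6\lesssim b_\nu .\tag{8}$$
By (6), Hölder's inequality and $K\le M$,
$$\begin{aligned}
\sum\phi(\nu)a_\nu^2b_\nu&\lesssim M^3\lambda^{1/2},\\
\sum\phi(\nu)k_\nu^{3/2}b_\nu^{3/2}&\lesssim K^{3/2}(\lambda M^2)^{3/4}\le KM^2\lambda^{3/4},\\
\sum\phi(\nu)k_\nu a_\nu^{1/3}b_\nu^{5/3}&\lesssim KM^2\lambda^{5/6}.
\end{aligned}\tag{9}$$

**Step 2: the pressure.** Let $\Gamma=1/(4\pi|x|)$, and let $\zeta\in C_c^\infty(B_1)$ equal $1$ near $0$. Write $P=P_1+P_2$, where
$$P_1=\mathcal R(u,u),\qquad\mathcal R(f,g)=\partial_i\partial_j(\zeta\Gamma)*(f_ig_j),\qquad P_2=\partial_i\partial_j\big((1-\zeta)\Gamma\big)*(u_iu_j).$$
For $s\in\{6/5,3/2,3\}$, the Calderón–Zygmund theorem gives
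$$\|\mathcal R(f,g)\|_{L^s(\nu+[-1,1]^3)}\lesssim\big\||f||g|\big\|_{L^s(I_\nu)} .\tag{10}$$
By (7), (9) and (10),
$$\int\phi\big(|u|^3+|P_1|^{3/2}\big)\lesssim M^3\lambda^{1/2}+KM^2\lambda^{3/4}\lesssim M^3\lambda^{3/4}.\tag{11}$$
The kernel defining $P_2$ is $O(\langle x\rangle^{-3})$, and $\langle x\rangle^{-3}\le\phi(x)$. Hence $\|P_2\|_\infty\lesssim M^2$, and (5) follows.

By (1), Young's inequality and Sobolev's inequality,
$$\|\phi P_2\|_3\lesssim\|\langle x\rangle^{-5/4}\|_3\,\|\phi|u|^2\|_1\lesssim M^2,\tag{12}$$
$$\|\phi^{1/2}\partial_3P_2\|_2\lesssim\|\langle x\rangle^{-17/8}\|_{3/2}\,\|\phi^{1/2}u\|_6\,\|\partial_3u\|_{3/2}\lesssim KM\lambda^{1/2}.\tag{13}$$

**Step 3: proof of (3).** Put $\mathcal B(f,g)=f\cdot g+2\mathcal R(f,g)$. The energy identity is
$$\partial_tF+2D=\int|u|^2\Delta\phi+\int\big(\mathcal B(u,u)+2P_2\big)\big(u_h\cdot\nabla_h\phi+u_3\partial_3\phi\big).$$
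The first integral is $O(M^2)$. The second has four parts.

*Horizontal flux of $\mathcal B$.* By (1) and (11), it is $O(\varepsilon M^3\lambda^{1/2}+KM^2\lambda^{3/4})$.

*Horizontal flux of $P_2$.* Apply the bound on $F$ and (12) with center $ne_3$, $n\in\mathbb Z$. On the slab $|x_3-n|\le1$ they give
$$\|\langle x_h\rangle^{-\varepsilon/2}u\|_2\lesssim M,\qquad\|\langle x_h\rangle^{-\varepsilon}P_2\|_3\lesssim M^2.$$
Also $\|\langle x_h\rangle^{-1+\varepsilon/2}\|_6\lesssim1$ there. So the integral of $\langle x_h\rangle^{-1-\varepsilon}|u||P_2|$ over the slab is $O(M^3)$. Summing with the weights $\varepsilon\langle n\rangle^{-3/2}$ gives $O(\varepsilon M^3)$.

*Vertical flux of $\mathcal B$.* Substitute $u=\bar u+w$ in $\int u_3\mathcal B(u,u)\partial_3\phi$, and use (7), (8) and (10) on each cube.

* In the term with three factors $\bar u$, integrate by parts in $x_3$. Put $\partial_3\bar u$ in $L^{3/2}$ and the other two factors in $L^6$.
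* In each mixed term, put one factor $w$ in $L^{3/2}$ and the other two factors in $L^6$. At least one of those two is $\bar u$.
* In the term with three factors $w$, put each in $L^3$.

The first two kinds contribute $O(\phi(\nu)k_\nu a_\nu^{1/3}b_\nu^{5/3})$ per cube. The last contributes $O(\phi(\nu)k_\nu^{3/2}b_\nu^{3/2})$. By (9), the total is $O(KM^2\lambda^{5/6})$.

*Vertical flux of $P_2$.* It equals $-2\int\phi\,(P_2\partial_3u_3+u_3\partial_3P_2)$, which is $O(KM^2\lambda^{1/2})$ by (12) and (13).

Adding these bounds proves (3).

**Step 4: proof of (4).** We have $\phi+x\cdot\nabla\phi=\partial_3(x_3\phi)-\varepsilon|x_h|^2\langle x_h\rangle^{-2}\phi$. Therefore
$$\partial_rF\big|_{r=1}=\varepsilon\int\frac{|x_h|^2}{1+|x_h|^2}\,\phi|u|^2+2\int x_3\phi\;u\cdot\partial_3u .$$
By (1) and (11), the last term has absolute value at most $2K(\int\phi|u|^3)^{1/3}\lesssim KM\lambda^{1/4}$. Apply the rescaled inequality for $1\le r\le2$ and integrate in $r$. Since $\phi(x/r)$ is comparable to $\phi(x)$ in this range, we obtain (4). ∎

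### 3.2. Planar Euler flows do not concentrate

**Lemma 5.** Let $v:\mathbb R^2\times[0,S]\to\mathbb R^3$ be weakly continuous in $L^2$, with $\|v(s)\|_2\le1$, $\nabla v\in L^2(\mathbb R^2\times(0,S))$ and $\operatorname{div}v_h=0$. Regard $v$ as a field on $\mathbb R^3$ independent of $x_3$, and suppose that
$$\operatorname{curl}\big(\partial_sv+\operatorname{div}(v\otimes v)\big)=0 .$$
If $v(0),v(S)\in H^1(\mathbb R^2)$, then $\|v(S)\|_4^2\lesssim\|\nabla v(0)\|_2$.

*Proof.* The horizontal components of the equation say that $\partial_sv_3+\operatorname{div}(v_hv_3)$ is independent of $x$. Translating a test function to spatial infinity shows that it vanishes. Together with the third component, this gives
$$\partial_s\theta+\operatorname{div}(v_h\theta)=0\qquad\text{for }\theta=v_3\text{ and for }\theta=\partial_1v_2-\partial_2v_1 .$$

In both cases $\theta$ and $\nabla v_h$ are square integrable in space-time. By the commutator lemma [DL, Lemma II.1], the spatial mollifications of $\theta$ satisfy
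$$\partial_s\theta_\delta+v_h\cdot\nabla\theta_\delta\to0\quad\text{in }L^1(\mathbb R^2\times(0,S)).$$
Each $\theta_\delta$ is Lipschitz on $[0,S]$ with values in $L^2$.

Let $G\in C^1(\mathbb R)$ satisfy $G(0)=0$ and $|G'(\tau)|\le C\min(1,|\tau|)$. Multiply by $G'(\theta_\delta)$, integrate, and let $\delta\to0$. Since $\theta(0),\theta(S)\in L^2$, we get
$$\int G(\theta(S))=\int G(\theta(0)).$$
Letting $G$ increase to $\tau^4$ or to $\tau^2$ gives $\|v_3(S)\|_4=\|v_3(0)\|_4$ and $\|\nabla v_h(S)\|_2=\|\nabla v_h(0)\|_2$. Finally, apply $\|f\|_4^2\lesssim\|f\|_2\|\nabla f\|_2$ to $v_3(0)$ and to $v_h(S)$. ∎

### 3.3. The a priori bound

**Proposition 6.** Suppose that $\|\partial_3u(t)\|_{3/2}\le K$ for $0\le t<T$. There is $L<\infty$ such that every cylinder $Q_r(y,t)\subset\mathbb R^3\times(0,T)$ satisfies
$$\sup_{t-r^2<s<t}\frac1r\int_{B_r(y)}|u(s)|^2+\frac1r\iint_{Q_r(y,t)}|\nabla u|^2+\frac1{r^2}\iint_{Q_r(y,t)}\big(|u|^3+|P|^{3/2}\big)\le L .\tag{14}$$

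*Proof.* **Step 1: parameters.** Assume $K\ge1$. For $\Lambda\ge2$ put $\sigma=C_0K\Lambda^{1/4}$. Fix $\Lambda$ so large that
$$c_0\Lambda^{1/3}\ge8\sigma,\qquad C_0(1+K)\lambda^{5/6}\le\lambda-1\quad\text{for all }\lambda\ge\Lambda .$$
For large $M$, use the weight $\phi$ with
$$\varepsilon=\Lambda^{1/3}/M .$$
At any time when $\sup_{y,r}F\le M^2$, Lemma 4 gives
$$r^2\partial_tF\le-D\qquad\text{if }\lambda\ge\Lambda,\tag{15}$$
$$F(y,2r,t)\ge F(y,r,t)-\sigma M+\frac{8\sigma}MF^{\rm out}(y,r,t)\qquad\text{if }\lambda\le\Lambda .\tag{16}$$

It suffices to find one large $M$ for which $\sup_{y,r}F\le M^2$ on $[0,T)$. Indeed, (3) and (15) then give $r^2\partial_tF+D\le C(K)M^2$ at all times. So the average of $\lambda$ over any time interval of length $r^2$ is at most $C(K)$, and (14) follows using (5).

Suppose there is no such $M$. Fix an integer $J$, to be chosen at the end in terms of $\Lambda$. We will let $M\to\infty$.

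By (2), $\sup_{y,r}F(y,r,0)\le M^2/4$ for large $M$. Let $t_*$ be the first time at which $\sup_{y,r}F=M^2$. After a translation and a Navier–Stokes rescaling, both depending on $M$, we have
$$F(0,1,t_*)\ge M^2-1 .$$
These operations preserve $K$ and the suprema of $F$. From now on the center is $y=0$, and we omit it.

**Step 2: going backward in time.** Put $r_k=2^k$ and $t_{-1}=t_*$. For $0\le k\le2J$, let $t_k$ be the largest $t\in[0,t_{k-1}]$ with $\lambda(r_k,t)\le\Lambda$. If there is none, let $t_k=0$. Set
$$f_k=F(r_k,t_k),\qquad o_k=F^{\rm out}(r_k,t_k),\qquad d_k=r_k^{-2}\int_{t_k}^{t_{k-1}}D(r_k,t)\,dt .$$
By (15), $f_k\ge F(r_k,t_{k-1})+d_k$. If $t_k>0$ and $k<2J$, then (16) applies at $t_k$, so
$$f_{k+1}\ge f_k-\sigma M+\frac{8\sigma}Mo_k+d_{k+1}.$$
For large $M$, induction gives
$$f_k\ge M^2-1-k\sigma M>\tfrac56M^2\qquad(0\le k\le2J).$$
At each step this lower bound forces $t_k>0$, so the induction continues. Since $f_{2J}\le M^2$, summation yields
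$$\sum_{k=1}^{2J}d_k+\frac{8\sigma}M\sum_{k=0}^{2J-1}o_k\le1+2J\sigma M .\tag{17}$$

Hence $o_k<M^2/2$ for some $k<J$. Along a sequence $M\to\infty$, we may take $k$ fixed. The tube $|x_h|<r_k$ then contributes at least $M^2/3$ to $f_k$.

The bound on $F$ at the centers $nr_ke_3$ shows that the part of the tube with $|x_3|>Hr_k$ contributes $O(M^2H^{-1/2})$. So, for an absolute constant $H$,
$$\frac1{r_k}\int_{|x_h|<r_k,\ |x_3|<Hr_k}|u(t_k)|^2dx\ge\frac{M^2}4 .\tag{18}$$

**Step 3: the Euler limit.** Here $C_*$ denotes constants depending only on $K,\Lambda,J$. Define
$$v^M(x,s)=M^{-1}u(x,t_{2J}+s/M),\qquad0\le s\le S_M:=M(t_k-t_{2J}).$$
Then
$$\partial_sv^M+\operatorname{div}(v^M\otimes v^M)+\nabla(M^{-2}P)=M^{-1}\Delta v^M .$$
On $(t_i,t_{i-1})$ we have $D(r_i,t)\ge M^2$, so $t_{i-1}-t_i\le r_i^2d_i/M^2$. Thus (17) gives
$$S_M\le C_*,\qquad\int_0^{S_M}\!\!\int\phi|\nabla v^M|^2\le C_* .$$
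At all times $\int\phi|v^M|^2\le1$ and $\|\partial_3v^M\|_{3/2}\le K/M$. At the two ends, the definition of the times $t_i$ gives
$$r_{2J}\int\phi(x/r_{2J})|\nabla v^M(0)|^2\le\Lambda,\qquad\int\phi|\nabla v^M(S_M)|^2\le\Lambda .\tag{19}$$

The function $M^{-2}P_2$ is bounded. Since $\zeta\Gamma\in L^2$ has compact support, $M^{-2}P_1$ is bounded in $L^\infty_sH^{-2}_{\rm loc}$. Hence $\partial_sv^M$ is bounded in $L^\infty_sH^{-3}_{\rm loc}$.

Extend $v^M$ to a fixed time interval by keeping it constant after $S_M$. By the Aubin–Lions and Arzelà–Ascoli theorems, along a subsequence $S_M\to S\ge0$ and $v^M\to v$ in $L^2_sL^2_{\rm loc}\cap C_sH^{-1}_{\rm loc}$. By (19) and Rellich's theorem, $v^M(S_M)\to v(S)$ in $L^2_{\rm loc}$.

The limit is independent of $x_3$. Since $\varepsilon\to0$, we have $\phi\to\langle x_3\rangle^{-3/2}$ locally uniformly, and $\int\langle x_3\rangle^{-3/2}dx_3>1$. Lower semicontinuity therefore shows that $v$ satisfies the hypotheses of Lemma 5 on $[0,S]$, with
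$$\|\nabla v(0)\|_{L^2(\mathbb R^2)}\le\Lambda^{1/2}/r_{2J}.$$
Combining (18), Hölder's inequality and Lemma 5 gives
$$\frac1{8H}\le\int_{|x_h|<r_k}|v(S)|^2dx_h\lesssim r_k\|v(S)\|_4^2\lesssim\Lambda^{1/2}\,2^{-J}.$$
The implicit constants are absolute, so this is false for large $J$. ∎

## 4. Proof of Theorem 1

We have $\omega\times e_3=\partial_3u-\nabla u_3$. Applying the Leray projection gives $\|\partial_3u\|_{3/2}\lesssim\|\omega_h\|_{3/2}$, as noted in [M]. So it suffices to reach a contradiction from $T<\infty$ and $\sup_t\|\partial_3u\|_{3/2}\le K$.

With Proposition 6 available, we can follow the scheme of [ESS]. We combine it with a comparison to lower-dimensional flows by compactness, as in [KRZ].

Let $\mathcal A$ be the set of suitable weak solutions on $\mathbb R^3\times(-\infty,0)$ that satisfy (14) on all cylinders and have $\|\partial_3v\|_{L^\infty_tL^{3/2}_x}\le K$. The equation bounds $\partial_tv$ locally in $L^{3/2}_tH^{-2}_x$. We may therefore take $v$ weakly continuous in $L^2_{\rm loc}$ up to $t=0$.

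By (A), every sequence in $\mathcal A$ has a subsequence converging to an element of $\mathcal A$. The convergence also holds weakly in $L^2_{\rm loc}$ at each time $t\le0$. The same applies to rescalings of $u$ whose time intervals exhaust $(-\infty,0)$.

**Step 1: an element of $\mathcal A$ with $\partial_3v=0$ is not singular at the origin.** Letting $r\to\infty$ in (14) gives $v\in L^\infty_tL^2(\mathbb R^2)$ and $\nabla v\in L^2(\mathbb R^2\times(-\infty,0))$.

Taking the curl as in Lemma 5, we see that $v_h$ is an energy-class solution of the planar Navier–Stokes equations, and that
$$\partial_tv_3+v_h\cdot\nabla v_3=\Delta v_3.$$
By planar uniqueness and regularity, $v_h$ is smooth and bounded for $-2\le t\le0$. Hence $v_3$ is bounded for $-1\le t\le0$.

**Step 2: a singular element that vanishes at time zero.** Let $(x_0,T)$ be a singular point of $u$. Take a limit of $ru(x_0+rx,T+r^2t)$ as $r\to0$. By (A), we obtain $V\in\mathcal A$ singular at the origin.

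The weak limit $u(T)$ has $\partial_3u(T)\in L^{3/2}$. Thus $r^2\partial_3u(x_0+r\,\cdot,T)\to0$ in $L^{3/2}_{\rm loc}$, and $\partial_3V(0)=0$. By (14), $V(0)\in L^2(\mathbb R^2)$. Consequently, for each $R$,
$$\int_{B_R}|rV(rx,0)|^2dx\le2R\int_{|x_h|<rR}|V(0)|^2dx_h\to0\qquad(r\to0).$$
A limit of $rV(rx,r^2t)$ is therefore an element $v\in\mathcal A$ that is singular at the origin and has $v(0)=0$.

**Step 3: $v$ is bounded on $\{|x|>R\}\times(-4,0)$ for some $R$.** Otherwise there are Lebesgue points $(x_n,t_n)$ with $|x_n|\to\infty$, $-4<t_n<0$ and $|v(x_n,t_n)|\to\infty$. By (A), a subsequence of $v(x+x_n,t+t_n)$ converges to an element of $\mathcal A$ singular at the origin.

This limit is independent of $x_3$, because $\partial_3v\in L^{3/2}(\mathbb R^3\times(-a,0))$ for every $a$. That contradicts Step 1.

**Step 4: conclusion.** By Step 3 and (B), $\operatorname{curl}v$ satisfies the hypotheses of (C) on $\{x_1>R+2\}\times(-2,0)$. It vanishes at $t=0$, so it vanishes on this whole set.

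By (B) and Step 3 again, almost every $t\in(-2,0)$ lies in an open interval on which $v$ is bounded on all of $\mathbb R^3$. The second part of (C) gives $\operatorname{curl}v(t)=0$ on $\mathbb R^3$. Thus $v(t)$ is harmonic, and (14) forces $v(t)=0$. This contradicts the singularity at the origin. ∎

## 5. A scale-invariant bound from two components

Let $0\le\chi\le1$ be smooth and radial, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Put $S_j=\chi(2^{-j}D)$ and $\Delta_j=S_j-S_{j-1}$. Fix $3<p<\infty$. Constants may now depend on $p$.

For a nonzero subspace $E\subset\mathbb R^3$, let $\nabla_E$ be the gradient along $E$, and let $u^\perp$ be the projection of $u$ onto $E^\perp$. Define
$$\kappa_j=2^{j(3/p-1)}\big(\|\Delta_ju^\perp\|_p+2^{-j}\|\nabla_E\Delta_ju\|_p\big),$$
$$n_j=2^{j/2}\|\Delta_ju\|_2,\qquad N=\sup_jn_j=\|u\|_{\dot B^{1/2}_{2,\infty}} .$$

We need two choices of $E$. If $E=\mathbb R\beta$, then $\partial_\beta(u\cdot\beta)=-\operatorname{div}u^\perp$, so
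$$\kappa_j\lesssim2^{j(3/p-1)}\|\Delta_j(u\times\beta)\|_p .\tag{20}$$
If $E=\beta^\perp$, the part of $u$ tangent to $E$ has planar divergence $-\partial_\beta(u\cdot\beta)$ and planar curl $\omega\cdot\beta$. The Calderón–Zygmund inequality on each plane gives
$$\kappa_j\lesssim2^{j(3/p-1)}\|\Delta_j(u\cdot\beta)\|_p+2^{j(3/p-2)}\|\Delta_j(\omega\cdot\beta)\|_p .\tag{21}$$

**Lemma 7.** We have $2^{-j}\|\Delta_ju\|_\infty\lesssim\kappa_j^{1/3}n_j^{2/3}$.

*Proof.* By scaling, take $j=0$. Let $f=\Delta_0u$ and let $e\in E$ be a unit vector. If $|f(x)|=a>0$, then $|f|\ge a/2$ on a segment through $x$, parallel to $e$, of length $a/\|\partial_ef\|_\infty$. Hence
$$a^3\le4\|\partial_ef\|_\infty\int_{\mathbb R}|f(x+se)|^2ds\lesssim\|\partial_ef\|_p\|f\|_2^2 .$$
The last step uses Bernstein's inequality in $\mathbb R^3$ for the first factor, and in the two transverse variables for the second. ∎

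**Proposition 8.** Suppose that for each $t<T$ there is a nonzero subspace $E(t)$ for which $\sup_j\kappa_j\le K$. Then
$$\sup_{t<T}\|u(t)\|_{\dot B^{1/2}_{2,\infty}}\lesssim\|u_0\|_{\dot B^{1/2}_{2,\infty}}+K^{1+3p/2}.$$

*Proof.* With $\langle\cdot,\cdot\rangle$ the $L^2$ pairing, put
$$\mathcal E_j=2^j\langle(I-S_j)u,u\rangle,\qquad\mathcal D_j=2^{-j}\langle(I-S_j)\nabla u,\nabla u\rangle,\qquad\Pi_j=2^{-j}\langle u\cdot\nabla u,S_ju\rangle .$$
Then $\mathcal D_j\ge\mathcal E_j\ge0$, the quantity $\sup_j\mathcal E_j$ is comparable to $N^2$, and
$$4^{-j}\mathcal E_j'+2\mathcal D_j=2\Pi_j .\tag{22}$$
None of these quantities involves $E(t)$. This is why no regularity of $E(t)$ is needed.

We claim that, with $\theta=1/(3p)$,
$$|\Pi_j|\lesssim K^{1+2\theta}(N^2+\mathcal D_j)^{1-\theta}.\tag{23}$$
To prove this, fix $t$ and rescale so that $j=0$. Choose orthonormal coordinates with each $e_i$ in $E$ or in $E^\perp$.

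**Step 1: bounds on dyadic blocks.** Define $r\in(2,3)$ by $2/r+1/p=1$, and set
$$X=K^\theta(N^2+\mathcal D_0)^{(1-\theta)/2}.$$
The claim is $|\Pi_0|\lesssim KX^2$. Interpolating Lemma 7 with the $L^2$ norm gives
$$\|\Delta_ku\|_r\lesssim2^{k(1-3/r)}K^\theta n_k^{1-\theta}.$$
We have $n_k\le N$ for all $k$, and $n_k\lesssim2^{-k/2}\mathcal D_0^{1/2}$ for $k\ge2$. Therefore
$$\|\Delta_ku\|_r\lesssim\begin{cases}2^{k(1-3/r)}X,&k\le0,\\[2pt]2^{-k(1-\frac5{3p})}X,&k\ge0.\end{cases}\tag{24}$$

Put $\ell=S_{-2}u$, $g=u-\ell=\sum_{k\ge-1}\Delta_ku$ and $m=S_2g$. Summing geometric series gives, for each $f\in\{\ell,S_0g,m\}$,
$$\|g\|_r+\|m\|_r+\|\nabla f\|_r\lesssim X,\qquad\|\nabla_Ef\|_p+\|\nabla f^\perp\|_p\lesssim K .\tag{25}$$

**Step 2: the flux.** Write $\mathcal T(a,b,c)=\int(a\cdot\nabla b)\cdot c$. It is antisymmetric in $b,c$ when $\operatorname{div}a=0$. The operator $I-S_0$ annihilates both $\ell$ and $\ell\cdot\nabla\ell$. Hence
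$$\Pi_0=-\mathcal T\big(u,u,(I-S_0)g\big)=-\mathcal T\big(g,\ell,(I-S_0)g\big)-\mathcal T(g,S_0g,g)+\mathcal T(\ell,m,S_0m).$$
In the last term the Fourier supports allowed us to replace $g$ by $m$.

Up to sign, each of the first two terms has the form $\sum_i\int g_i\,\partial_if\cdot\tilde g$, with $f\in\{\ell,S_0g\}$ and $\tilde g\in\{g,(I-S_0)g\}$.

If $e_i\in E$, the integral is at most $\|g\|_r\|\partial_if\|_p\|\tilde g\|_r\lesssim KX^2$.

If $e_i\in E^\perp$, expand $g_i$ and $\tilde g$ in blocks with indices $k,k'\ge-1$. Since $\hat f$ is supported in $|\xi|\le2$, only $|k-k'|\le4$ contributes. By (24) and (25), the integral is at most a constant times
$$\sum_{k\ge-1}2^{k(1-3/p)}K\cdot X\cdot2^{-k(1-\frac5{3p})}X\lesssim KX^2 .$$

The third term is a commutator:
$$\mathcal T(\ell,m,S_0m)=\tfrac12\sum_i\big\langle[S_0,\ell_i]\,\partial_im,\ m\big\rangle .$$
The kernel of $S_0$ has a finite first moment, so
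$$\|[S_0,\ell_i]\partial_im\|_{r'}\lesssim\min\big(\|\nabla\ell_i\|_r\|\partial_im\|_p,\ \|\nabla\ell_i\|_p\|\partial_im\|_r\big).$$
Use the first bound when $e_i\in E$ and the second when $e_i\in E^\perp$. By (25), this term is also $O(KX^2)$. This proves (23).

**Step 3: conclusion.** By (22), (23) and Young's inequality,
$$4^{-j}\mathcal E_j'+\mathcal E_j\le\tfrac12\sup_k\mathcal E_k+CK^{2+3p}.$$
For $T'<T$, the quantity $Y=\sup_{j,\,t\le T'}\mathcal E_j(t)$ is finite. Integrating the inequality gives
$$Y\le\sup_j\mathcal E_j(0)+\tfrac12Y+CK^{2+3p}.$$
Absorb $Y/2$ and let $T'\to T$. ∎

Recall the embeddings $\dot B^{1/2}_{2,\infty}\subset L^{3,\infty}\subset\dot B^{-1+3/p}_{p,\infty}$. Taking $p=4$ in (20) and Proposition 8 shows that a weak-$L^3$ bound passes from two components to all three:
$$\sup_{t<T}\|u\|_{L^{3,\infty}}\lesssim\|u_0\|_{\dot B^{1/2}_{2,\infty}}+\Big(\sup_{t<T}\ \inf_{\gamma\in\mathbb S^2}\|u\times\gamma\|_{L^{3,\infty}}\Big)^7 .$$

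## 6. Proofs of Theorems 2 and 3

Both proofs use the same limit. Suppose that $T<\infty$ and that $u$ is bounded in $\dot B^{1/2}_{2,\infty}$. Choose $(x_n,t_n)$ with $t_n\to T$ and
$$A_n:=|u(x_n,t_n)|=\sup_{t\le t_n}\|u(t)\|_\infty\to\infty .$$
Set $v_n(x,t)=A_n^{-1}u(x_n+x/A_n,\,t_n+t/A_n^2)$.

By [KNSS, §§4 and 6], a subsequence converges locally uniformly, with its spatial derivatives, to a bounded mild solution $v$ on $\mathbb R^3\times(-\infty,0]$. It satisfies $|v(0,0)|=1$. By Fatou's lemma, $v$ is bounded in $\dot B^{1/2}_{2,\infty}$ and in $L^{3,\infty}$.

Since $v\ne0$, (D) provides a sequence $\mu_n\to\infty$ such that
$$\mu_nv(\mu_n\cdot,0)\rightharpoonup W\ne0\quad\text{weakly-}*\text{ in }L^{3,\infty}.\tag{26}$$

### Proof of Theorem 2

For $3<p,q<\infty$ we have $L^3\subset\dot B^{-1+3/p}_{p,q}$ and $L^{3/2}\subset\dot B^{-2+3/p}_{p,q}$. So it suffices to prove the Besov statements.

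Suppose one of them fails. After moving the initial time, (20) or (21) provides subspaces $E(t)$ with $\|(\kappa_j)\|_{\ell^q}\le K$. Proposition 8 bounds $N$, so the limits $v$ and $W$ exist.

By Lemma 7, the sequence $(2^{-j}\|\Delta_ju(t)\|_\infty)_j$ is bounded in $\ell^{3q}$, uniformly in $t$. By scale invariance and Fatou's lemma, $v(0)\in\dot B^{-1}_{\infty,3q}$. In particular,
$$2^{-j}\|\Delta_jv(0)\|_\infty\to0\qquad(j\to-\infty).$$
Hence $\Delta_jW=0$ for every $j$. Since $W\in L^{3,\infty}$, this gives $W=0$, contradicting (26). ∎

### Proof of Theorem 3

By (20) and Proposition 8, $N$ is bounded, so $v$ and $W$ exist. Suppose that one of the integrals in the theorem is finite. By scale invariance, the corresponding integral for $v_n$ over any bounded time interval tends to zero.

Fatou's lemma and compactness of $\mathbb S^2$ then give, for almost every $t<0$, a unit vector $\beta(t)$ with
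$$v(t)\cdot\beta(t)\equiv0 .$$
In the $\dot H^{3/2}$ case, Sobolev's inequality first gives $\nabla(v\cdot\beta)=0$, and the constant vanishes because $v(t)\in L^{3,\infty}$. Note also that $v$ is bounded in $L^4$, since it is bounded in $L^\infty\cap L^{3,\infty}$.

*Case 1: two of the vectors, $\beta(t')$ and $\beta(t'')$, are not parallel.* For every $t<0$ we have $v(0)-v(t)\in L^2$. Indeed, $(e^{|t|\Delta}-I)v(t)\in L^2$ by the $\dot B^{1/2}_{2,\infty}$ bound, and the Duhamel term is in $L^2$ by the $L^4$ bound.

Hence $v(0)\cdot\beta(t')$ and $v(0)\cdot\beta(t'')$ belong to $L^2$. Since $\|\mu f(\mu\,\cdot)\|_2=\mu^{-1/2}\|f\|_2$, the field $W$ is orthogonal to both vectors. It is therefore parallel to a fixed direction. Being divergence free, it is constant along that direction. As $W\in L^{3,\infty}$, it vanishes, contradicting (26).

*Case 2: all the vectors are parallel.* Then $v\cdot\beta\equiv0$ for a fixed $\beta$. The equation shows that the pressure of $v$ is constant along $\beta$. This pressure is $(-\Delta)^{-1}\partial_i\partial_j(v_iv_j)\in L^2$, so it is zero. Thus
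$$\partial_tv+v\cdot\nabla v=\Delta v .$$
Nash's smoothing estimate [N] is unaffected by a bounded divergence-free drift. It gives
$$\|v(0)\|_\infty\lesssim|t|^{-3/8}\|v(t)\|_4\to0\qquad(t\to-\infty),$$
which contradicts $|v(0,0)|=1$. ∎
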